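\documentclass[12pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\dH{\dim_{\mathcal H}}
\def\R{\mathbb R}
\def\e{\epsilon}
\def\cL{\mathcal L}
\def\cD{\mathcal D}
\def\cC{\mathcal C}

\begin{document}

\title{An incidence estimate and the pinned distance problem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact set $E\subset\R^3$ of Hausdorff dimension greater than $\frac53$ contains a point whose pinned distance set has positive Lebesgue measure. The previous threshold, due to Du, Ou, Ren and Zhang, was $\frac{12}{7}$. More generally, we lower their threshold $\frac d2+\frac14-\frac1{8d+4}$ for every $d\geq3$: to $\frac d2+\frac14-\frac1{4d}$ when $d$ is odd, and to
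$$\frac{4d(d+1)}{7d+4+\sqrt{d^2+8}}=\frac d2+\frac14-\frac3{8d}+O(d^{-2})$$
when $d$ is even. We also bound the dimension of the set of exceptional pins. The geometric input is an incidence estimate for lines in $\R^d$, deduced from the planar Furstenberg estimate of Ren and Wang. It lets us apply refined decoupling at a scale adapted to the pins, and reach that scale by ball inflation at a controlled cost.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Falconer distance conjecture}
For a compact set $E\subset\R^d$, $d\geq 2$, let $\Delta(E)=\{|x-y|:x,y\in E\}$. Falconer (\cite{Fal85}) showed that $|\Delta(E)|>0$ if $\dH(E)>\frac{d+1}2$, and his conjecture asserts that $\dH(E)>\frac d2$ is enough. A proof of the conjecture was released by OpenAI (\cite{OAI}) in September 2026; see also \cite{ILLLR}, \cite{BIY}. In that theorem both $x$ and $y$ vary.

Throughout, a \emph{Frostman measure of exponent $s$} is a compactly supported probability measure with $\mu(B(x,r))\lesssim r^s$ for all $x$ and $r$. A Borel set of dimension greater than $s$ carries such a measure (see \cite{Mat15}).

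\subsection{Pinned distance problem}
The pinned problem asks for a single point $x\in E$ such that
$$\Delta_x(E)=\{|x-y|:y\in E\}$$
has positive measure. Denote the set of exceptional pins by
$$\mathcal E(E)=\{x\in\R^d:|\Delta_x(E)|=0\}.$$
Peres and Schlag (\cite{PS00}) proved that, for $d\geq2$,
\begin{equation}\label{PS}
\dH\mathcal E(E)\leq d+1-\dH(E).
\end{equation}
By means of an $L^2$-identity, Liu (\cite{Liu19}) connected the problem to restriction theory.

\begin{theorem}[Liu]\label{Liu}
Suppose that $\int_{S^{d-1}}|\widehat\lambda(r\omega)|^2d\omega\lesssim_\e r^{-\beta(\alpha)+\e}$ for all Frostman measures $\lambda$ of exponent $\alpha$. Then
$$\dH\mathcal E(E)\leq\inf\{\alpha:\dH(E)+\beta(\alpha)>d\}.$$
\end{theorem}

Du and Zhang (\cite{DZ19}) showed that one may take $\beta(\alpha)=\frac{d-1}d\alpha$. Later progress came from removing heavy wave packets before estimating in $L^2$. In this way Guth, Iosevich, Ou and Wang (\cite{GIOW}) reached the pinned threshold $\frac54$ in the plane, and Du, Iosevich, Ou, Wang and Zhang (\cite{DIOWZ}) reached $\frac d2+\frac14$ in even dimensions. To our knowledge, the best pinned result for $d\geq 3$ is the following (\cite{DORZ}).

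\begin{theorem}[Du, Ou, Ren, Zhang]\label{DORZ}
If $E\subset\R^d$, $d\geq3$, is compact and $\dH(E)>\frac d2+\frac14-\frac1{8d+4}$, then $|\Delta_x(E)|>0$ for some $x\in E$.
\end{theorem}

This is the threshold that Theorem \ref{Liu} would give with $\beta(\alpha)=\frac d{d+1}\alpha$. We obtain a larger exponent. Put
$$\beta_d(\alpha)=\frac{(d-1)\alpha+\min\{q_d\,\alpha,\lceil\alpha\rceil\}}{d+1},\qquad q_d=1+\frac2{d+\sqrt{d^2+8}}.$$
The function $\beta_d$ is left-continuous, and $\frac d{d+1}\alpha<\beta_d(\alpha)<\alpha$ when $\alpha$ is not an integer.

\begin{theorem}\label{main}
Let $E\subset\R^d$, $d\geq3$, be compact and $0<\alpha\leq\min\{\dH(E),d-1\}$. If $\dH(E)+\beta_d(\alpha)>d$, then $\dH\mathcal E(E)<\alpha$.
\end{theorem}

\begin{corollary}\label{cor}
Let $E\subset\R^d$, $d\geq3$, be compact, with
$$\dH(E)>s_d:=\begin{cases}\dfrac d2+\dfrac14-\dfrac1{4d},&d\text{ odd},\\[3mm]\dfrac{4d(d+1)}{7d+4+\sqrt{d^2+8}},&d\text{ even}.\end{cases}$$
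Then $\dH\mathcal E(E)\leq s_d$. In particular $|\Delta_x(E)|>0$ for some $x\in E$.
\end{corollary}

\begin{proof}
If $d$ is odd, then $s_d=\frac{(d+1)(2d-1)}{4d}$ and $q_d\geq\frac{2d}{2d-1}$, so $q_ds_d\geq\frac{d+1}2=\lceil s_d\rceil$. If $d$ is even, then $s_d=\frac{d(d+1)}{2d+q_d}$ and $q_d<1+\frac1d$, so $q_ds_d<\frac{d(d+1)^2}{2d^2+d+1}<\frac d2+1=\lceil s_d\rceil$. In both cases $s_d+\beta_d(s_d)=d$. Apply Theorem \ref{main} with $\alpha=s_d$.
\end{proof}

The first few values are as follows.
\begin{center}
\begin{tabular}{c|ccccc}
$d$&3&4&5&6&7\\\hline
Theorem \ref{DORZ}&1.7143&2.2222&2.7273&3.2308&3.7333\\
Corollary \ref{cor}&1.6667&2.1681&2.7000&3.1919&3.7143
\end{tabular}
\end{center}
We do not reach the conjectured pinned threshold $\frac d2$, and we do not improve the planar threshold $\frac54$.

\subsection{Associated distance measures}
Theorem \ref{main} comes from a statement about measures.

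\begin{theorem}\label{ac}
Let $\lambda,\mu$ be Frostman measures on $\R^d$, $d\geq3$, of exponents $\alpha,s$ respectively, where $0<\alpha\leq\min\{s,d-1\}$ and $s+\beta_d(\alpha)>d$. Suppose that $\lambda(H)\mu(H)=0$ for every affine hyperplane $H$. Then for $\lambda$-a.e. $x$ the image of $\mu$ under $y\mapsto|x-y|$ is absolutely continuous.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The set $\mathcal E=\mathcal E(E)$ is Borel, because $x\mapsto|\Delta_x(E)|$ is upper semicontinuous. Suppose $\dH\mathcal E\geq\alpha$. Choose $\alpha'<\alpha$ and $\alpha'<s<\dH(E)$ with $s+\beta_d(\alpha')>d$. Take Frostman measures $\lambda$ on $\mathcal E$ and $\mu$ on $E$ of exponents $\alpha'$ and $s$. If $\mu(H)>0$ for a hyperplane $H$, then $\dH(E\cap H)\geq s$, and \eqref{PS} applied inside $H$ gives $\dH(\mathcal E\cap H)\leq d-s<\alpha'$. Hence $\lambda(H)=0$. So Theorem \ref{ac} applies, and it contradicts $\lambda(\mathcal E)=1$.
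\end{proof}

\subsection{An incidence estimate and ball inflation}
Given a scale $\delta>0$, define the truncated energy of a measure $\sigma$ on $\R^d$ by
$$I_v(\sigma)=\iint\max\{|z-z'|,\delta\}^{-v}\,d\sigma(z)\,d\sigma(z').$$
For a measure on a set of lines we use the same notation, with $|z-z'|$ replaced by the sine $\angle(L,L')$ of the angle between the directions of $L$ and $L'$.

\begin{theorem}\label{inc}
Let $d\geq2$ and $1\leq k\leq d-1$ be integers, and let $k-1<\alpha<v$ with $\alpha+v\leq2k$. Given $\e>0$ and $C_0\geq1$, there is $\eta>0$ such that the following holds for all small $\delta$. Let $\sigma$ be a finitely supported probability measure on $B(0,C_0)\subset\R^d$, and let $\cL$ be a finite set of lines. For each $z\in\operatorname{supp}\sigma$ let $\Theta_z$ be a probability measure on those lines of $\cL$ that pass within $C_0\delta$ of $z$. If $I_v(\sigma)\leq\delta^{-\eta}$ and $I_\alpha(\Theta_z)\leq\delta^{-\eta}$ for all $z$, then
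$$\#\cL\geq\delta^{-\alpha-\frac{\alpha+v}2+\e}.$$
\end{theorem}

Here is how it is used. Refined decoupling gives the exponent $\frac{(d-1)\alpha+w}{d+1}$ if the relevant tubes of width $\delta$ have $\lambda$-mass at most $\delta^w$. Ren's radial projection theorem (\cite{Ren}) provides any $w<\alpha$, which leads to Theorem \ref{DORZ}. Theorem \ref{inc} provides $w=\frac{\alpha+v}2$ on a range of scales where $\lambda$ is at least $v$-dimensional. On a range where $\lambda$ is at most $v$-dimensional, it shows instead that a typical tube meets few cubes, so ball inflation across that range is cheap. We cross ranges of the second kind until we meet one of the first kind, and decouple there.

Several ideas are borrowed. The passage to the extension operator is that of \cite{Liu19}. The removal of heavy tubes and refined decoupling come from \cite{GIOW}. Multi-scale removal of tubes and $L^2$ ball inflation were developed in the plane by Liu (\cite{Liu26}) and by Gan, Liu and Wu (\cite{GLW}). Our choice of scales is a variant of the one in \cite{GLW}, in the tradition of Keleti and Shmerkin (\cite{KS19}). Angular cutoffs, and decreasing sequences of cutoffs of low complexity, appear in the proof of Falconer's conjecture as presented in \cite{ILLLR}. Generic projections and slicing were used for related purposes in \cite{DIOWZ}, \cite{OSW}. The closest relatives of Theorem \ref{inc} that we know are Ren's bound $\delta^{-2\alpha-\e}$ (\cite{Ren}) and the estimates for orthogonal projections in \cite{CCLLMS}. The improvement comes from using Theorem \ref{inc} to balance ball inflation against decoupling.

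\vskip.125in
{\bf Notation.} $X\lesssim Y$ means $X\leq CY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. The constant may depend on $\e$ and on other fixed data, but never on the scales. From Section \ref{lemmas} on, $X\lessapprox Y$ means $X\lesssim R^{O(\e)}Y$. Constants in $O(\cdot)$ inside an exponent, and in Lemma \ref{scales}, depend only on $d,\alpha,s$. We write $\|\sigma\|$ for total mass, $L(\rho)$ for the $\rho$-neighborhood of a line $L$, and $z_Q$ for the center of a cube $Q$. Finally $\widehat\mu(\xi)=\int e^{-2\pi iy\cdot\xi}d\mu(y)$.

\section{Proof of Theorem \ref{inc}}
A nonempty $\delta$-separated set $Z$ is a $(\delta,a,K)$-set if $\#(Z\cap B(z,r))\leq Kr^a\#Z$ for all $z$ and all $r\geq\delta$. We use the discretized Furstenberg estimate \cite[Theorem 4.1]{RW}, stated with lines in place of dyadic tubes.

\begin{theorem}[Ren, Wang]\label{RW}
Let $0<a\leq1$, $0<b\leq2$, $\e>0$, $C_0\geq 1$. There is $\eta>0$ such that the following holds for small $\delta$. Let $Z\subset B(0,C_0)\subset\R^2$ be a $(\delta,b,\delta^{-\eta})$-set and $\cL$ a set of lines. Suppose that for each $z\in Z$ the directions of the lines of $\cL$ passing within $C_0\delta$ of $z$ contain a $(\delta,a,\delta^{-\eta})$-set. Then $\#\cL\geq\delta^{-a-\min\{b,\frac{a+b}2,1\}+\e}$.
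\end{theorem}

Write $K=\delta^{-\eta}$.

\vskip.1in
\emph{The case $d=2$.} By Markov's inequality, $\int\max\{|z-z'|,\delta\}^{-v}d\sigma(z')\leq2K$ on a set of $z$ of measure at least $\frac12$. The restriction of $\sigma$ to this set gives mass $\lesssim Kr^v$ to balls of radius $r\geq\delta$. Pigeonholing the masses of $\delta$-squares, we find a $(\delta,v,K^2)$-set in $\operatorname{supp}\sigma$. The same argument applies to the directions of each $\Theta_z$. Since $\frac{\alpha+v}2\leq\min\{v,1\}$, Theorem \ref{RW} gives the result.

\vskip.1in
\emph{The case $d=k+1\geq3$.} Put $n=k-1$. Choose a $2$-dimensional subspace $V$ uniformly at random, then $\xi$ uniformly in $V^\perp\cap B(0,2C_0)$, and let $W=V+\xi$. Let $\sigma_W$ be $\delta^{-n}$ times the restriction of $\sigma$ to the $\delta$-neighborhood of $W$. Let $\Theta_{z,V}$ be $\delta^{-n}$ times the restriction of $\Theta_z$ to the lines whose unit direction is within $\delta$ of $V$.

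A given unit vector is within $\delta$ of $V$ with probability $\approx\delta^n$. Two directions at angle $\vartheta$ both have this property with probability $\lesssim\delta^{2n}\max\{\vartheta,\delta\}^{-n}$. Likewise, a given point of $B(0,C_0)$ is within $\delta$ of $W$ with probability $\approx\delta^n$, conditionally on any $V$. Two points $z,z'$ both have this property with probability $\lesssim\delta^{2n}\max\{|z-z'|,\delta\}^{-n}$. Therefore
$$\mathbb E\|\Theta_{z,V}\|\approx1,\qquad\mathbb E\|\Theta_{z,V}\|^2\lesssim\mathbb E\,I_{\alpha-n}(\Theta_{z,V})\lesssim K,\qquad\mathbb E\,I_{v-n}(\sigma_W)\lesssim K.$$
Call $z$ good for $V$ if $\|\Theta_{z,V}\|\geq c$ and $I_{\alpha-n}(\Theta_{z,V})\leq CK^2$. For suitable $c,C$, the Paley--Zygmund and Markov inequalities show that each $z$ is good with probability $\gtrsim K^{-1}$. So the restriction $\sigma_W'$ of $\sigma_W$ to the good points satisfies $\mathbb E\|\sigma'_W\|\gtrsim K^{-1}$.

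Let $\cL_W$ be the union of the supports of $\Theta_{z,V}$ over $z\in\operatorname{supp}\sigma_W$. If $L\in\cL_W$, then its direction is within $\delta$ of $V$. Moreover $\xi$ lies within $O(\delta)$ of the projection of $L\cap B(0,2C_0)$ to $V^\perp$, a set of diameter $O(\delta)$. Hence $\mathbb E\#\cL_W\lesssim\delta^{2n}\#\cL$. Comparing expectations, we find $W$ with
$$1+K^{-1}I_{v-n}(\sigma_W)+\frac{\#\cL_W}{\delta^{2n}\#\cL}\lesssim K\|\sigma_W'\|.$$
Since $\|\sigma_W'\|^2\lesssim I_{v-n}(\sigma_W)$, we get $K^{-1}\lesssim\|\sigma'_W\|\lesssim K^2$, and then
$$I_{v-n}\big(\sigma'_W/\|\sigma'_W\|\big)\lesssim K^3,\qquad\#\cL_W\lesssim K^3\delta^{2n}\#\cL.$$
Normalize $\sigma'_W$ and the $\Theta_{z,V}$, and project the points and lines orthogonally to $W$. Points and directions move by $O(\delta)$, so energies change by bounded factors. The planar case, with exponents $\alpha-n$ and $v-n$, gives $\#\cL_W\geq\delta^{2n-\alpha-\frac{\alpha+v}2+\frac\e2}$. This suffices if $\eta$ is small.

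\vskip.1in
\emph{The case $d>k+1$.} Let $\Gamma:\R^d\to\R^{k+1}$ be a matrix with independent standard Gaussian entries. Almost surely it maps each line of $\cL$ to a line. For fixed $z$ and fixed $L,L'$ we have
$$|\Gamma z|=|z|\,|g|,\qquad\angle(\Gamma L,\Gamma L')\geq\angle(L,L')\,|g'|/\|\Gamma\|,$$
where $g,g'$ are standard Gaussian vectors of dimensions $k+1$ and $k$. (Take orthonormal $e,e'$ whose span contains both directions, with $e$ along $L$. Then $g'$ is the component of $\Gamma e'$ orthogonal to $\Gamma e$.) Our hypotheses imply $v<k+1$ and $\alpha<k$, so $|g|^{-v}$ and $|g'|^{-\alpha}$ are integrable. Hence there is $\Gamma$ with $\|\Gamma\|\lesssim1$ and
$$I_v(\Gamma\sigma)+\int I_\alpha(\Gamma\Theta_z)\,d\sigma(z)\lesssim K.$$
After discarding at most half of $\sigma$, we have $I_\alpha(\Gamma\Theta_z)\lesssim K$ for every $z$. The previous case, applied to the image, completes the proof.\qed

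\section{Some lemmas on Frostman measures}\label{lemmas}
From now on $\lambda,\mu$ are as in Theorem \ref{ac}. The complement of the diagonal is a countable union of products of small separated balls. So, after restricting, normalizing and applying a similarity, we may assume
$$X:=\operatorname{supp}\lambda\subset B(0,10^{-3}),\qquad Y:=\operatorname{supp}\mu\subset B(-\tfrac12e_d,10^{-3}).$$
Write $\omega(x,y)=\frac{x-y}{|x-y|}$ and $k=\lceil\alpha\rceil$. We decrease $\alpha$ slightly, keeping $s+\beta_d(\alpha)>d$. Then both measures are Frostman of some exponent $\alpha_0$ with $k-1<\alpha<\alpha_0\leq k$. Put
$$w=\min\{q_d\alpha,k\},\qquad u=2w-\alpha,\qquad A=\frac{2\alpha-w}{(d+1)\alpha}.$$
Then $\alpha<u\leq2k-\alpha$, $0<A<\frac12$ and $\beta_d(\alpha)=(1-A)\alpha$. Also
\begin{equation}\label{balance}
\frac{v-\alpha}2\leq Av\qquad\text{for all }v\leq u.
\end{equation}
Indeed, it is enough to check $v=u$. With $q=w/\alpha$, the inequality then reads $(d+1)(q-1)\leq(2-q)(2q-1)$. This holds for $1\leq q\leq q_d$, with equality at $q_d$.

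\begin{lemma}\label{thin}
There are Borel sets $G\subset X\times Y$, of $\lambda\times\mu$-measure arbitrarily close to $1$, such that
\begin{equation}\label{thineq}
\mu\{y:(x,y)\in G,\ |\omega(x,y)-\omega|\leq r\}\leq C_G\,r^\alpha
\end{equation}
for all $x\in X$, $\omega\in S^{d-1}$ and $r>0$.
\end{lemma}

\begin{proof}
Ren's theorem \cite[Theorem 1.13]{Ren} applies to separated Frostman measures of exponent $\alpha_0$ in the unit ball, when $k-1<\alpha<\alpha_0\leq k\leq d-1$, and gives the following. Let $K$ be large and $0<r_0\leq1$. Let $B_1$ be the set of pairs $(x,y)$ that lie together in the $r_0$-neighborhood of a $k$-plane, that neighborhood having $(\lambda+\mu)$-mass at least $K^{-1}$. Then there is a set $B_2$ with $\lambda\times\mu(B_2)\lesssim K^{-1}$, uniformly in $r_0$, such that
$$\mu\{y\in T:(x,y)\notin B_1\cup B_2\}\leq C(K,r_0)\,r^\alpha$$
for every $x\in X$ and every $r$-tube $T$ through $x$.

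It remains to see that $\lambda\times\mu(B_1)\to0$ as $r_0\to0$ with $K$ fixed. Both measures vanish on $(k-1)$-planes, so only finitely many $k$-planes $\Pi_j$ have $(\lambda+\mu)(\Pi_j)\geq K^{-1}$. By compactness, inside the unit ball each neighborhood in the definition of $B_1$ lies within $o(1)$ of some $\Pi_j$. So the upper limit of $\lambda\times\mu(B_1)$ is at most $\sum_j\lambda(\Pi_j)\mu(\Pi_j)=0$.
\end{proof}

Fix such a set $G$. The next lemma is the only place where Theorem \ref{inc} is used.

\begin{lemma}\label{tubes}
Let $\alpha<v\leq u$ and $0<\e<1$. There is $\eta>0$ such that the following holds for large $R$. Let $Q$ be a cube of side $\ell\leq1$, let $\rho\geq R^{-1}$, and let $\sigma\leq\lambda$ be a measure on $Q$ with
$$\sigma(B(z,r))\leq M(r/\ell)^v\qquad\text{for all $z$ and all }r\geq\min\{\rho,\ell\}.$$
Call a line $L$ heavy if $\sigma(L(2\rho))>\Lambda:=R^\e M(\rho/\ell)^{\frac{\alpha+v}2}$. Then the set $B$ of pairs $(x,y)\in G$ that span a heavy line satisfies $\sigma\times\mu(B)\leq R^{-\eta}\|\sigma\|$.
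\end{lemma}

\begin{proof}
Let $\delta=\rho/\ell$. Since $\|\sigma\|\lesssim M$, no line is heavy if $\delta\geq R^{-\e/(2d)}$. So assume $R^{-1}\leq\delta<R^{-\e/(2d)}$, and suppose the conclusion fails. Then the points $x$ with $\mu\{y:(x,y)\in B\}\geq\frac12R^{-\eta}$ have $\sigma$-measure at least $\frac12R^{-\eta}\|\sigma\|$.

Sample $n=\lceil\delta^{-\alpha}\rceil$ points $y_j$ independently from $\mu$. For $x$ as above, let $\Theta_x$ give mass $\frac1n$ to the line through $x$ and $y_j$, for each $j$ with $(x,y_j)\in B$. By \eqref{thineq},
$$\mathbb E\,I_\alpha(\Theta_x)\lesssim n^{-1}\delta^{-\alpha}+\log(1/\delta)\lesssim\log R.$$
If $\eta$ is small, then $nR^{-\eta}\to\infty$. By the Chebyshev and Markov inequalities, with probability $1-o(1)$ we have $\|\Theta_x\|\geq\frac14R^{-\eta}$ and $I_\alpha(\Theta_x)\leq R^\eta$. Fix a sample for which this holds on a set $Z\subset X\cap Q$ with $\sigma(Z)\geq\frac14R^{-\eta}\|\sigma\|$. After normalization, $I_\alpha(\Theta_x)\lesssim R^{3\eta}$ for $x\in Z$.

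For each $j$ choose a maximal family of heavy lines through $y_j$ with mutual angles at least $100\rho$. Their $2\rho$-neighborhoods are disjoint on $X$, so there are at most $\|\sigma\|/\Lambda$ of them. The union $\cL$ of these families has $\#\cL\leq n\|\sigma\|/\Lambda$. Replace each line in the support of $\Theta_x$ by a line of $\cL$ through the same $y_j$ at angle $O(\rho)$. The new line passes within $O(\rho)$ of $x$. The energy changes by a bounded factor, because $\rho\leq\delta$.

Rescale $Q$ to a unit cube at the origin. The normalized restriction of $\sigma$ to $Z$ becomes a probability measure $\sigma'$ with $\sigma'(B(z,r))\leq Jr^v$ for $r\geq\delta$, where $J=\lceil4R^\eta M/\|\sigma\|\rceil$. Thus $I_v(\sigma')\lesssim J\log R$. Moving the mass of each $\delta$-cube to one of its points in the rescaled $Z$, we may assume that $\sigma'$ has finite support. Let $\sigma''$ be the average of $J$ translates of $\sigma'$ by independent uniform vectors in the unit ball. As $v<d$,
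$$\mathbb E\,I_v(\sigma'')\lesssim J^{-1}I_v(\sigma')+1\lesssim\log R.$$
Fix translations for which $I_v(\sigma'')\lesssim\log R$, and translate $\cL$ and the $\Theta_x$ along with $\sigma'$. All energies are now $\lesssim\delta^{-6d\eta/\e}$. For small $\eta$, Theorem \ref{inc} yields
$$\delta^{-\alpha-\frac{\alpha+v}2+\frac\e2}\leq J\,\#\cL\lesssim R^\eta M\delta^{-\alpha}/\Lambda.$$
Hence $\Lambda\lesssim R^{\eta+\e/2}M\delta^{\frac{\alpha+v}2}$, which is false if $\eta<\e/2$ and $R$ is large.
\end{proof}

We next sort the pins by the behavior of $\lambda$ around them. Let $1/\e$ be a large integer and let $R$ be large. For $a\in[0,1]$ let $Q_a(x)$ be the half-open dyadic cube containing $x$ with side in $(\frac12R^{-a},R^{-a}]$. A \emph{profile} is a continuous nondecreasing function $h$ on $[0,1]$ with $h(0)=0$ and $h(a)\geq\alpha a$.

\begin{lemma}\label{profiles}
Outside a set of $\lambda$-measure $\lesssim R^{-\e}$, the set $X$ is a disjoint union of Borel sets $X_h$ such that
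$$\lambda(Q_a(x))=R^{-h(a)+O(\e)}\qquad(x\in X_h,\ 0\leq a\leq1).$$
Here $h$ runs over a finite set of profiles that does not depend on $R$.
\end{lemma}

\begin{proof}
Define $h_x$ by $\lambda(Q_a(x))=R^{-h_x(a)}$. Discard $x$ if $h_x(0)>\e$, or if $h_x((i+1)\e)>h_x(i\e)+(d+1)\e$ for some $i$. A cube $Q_{i\e}$ contains $\lesssim R^{d\e}$ cubes $Q_{(i+1)\e}$, so the discarded set has measure $\lesssim R^{-\e}$. For any other $x$, let $h(0)=0$, let $h(i\e)$ be $h_x(i\e)+\e$ rounded up to a multiple of $\e$ for $i\geq1$, and interpolate linearly. The Frostman condition gives $h(a)\geq\alpha a$ for large $R$. Also $|h-h_x|=O(\e)$, and there are finitely many possible $h$.
\end{proof}

\begin{lemma}\label{scales}
For every profile $h$ there are $0=a_0<\dots<a_n<1-2\e$, with $n=O(\e^{-1/2}\log\frac1\e)$, and $v_0,\dots,v_{n-1}\in(\alpha,u]$, such that the following hold with $a_{n+1}=\frac{1+a_n}2$ and $\kappa_i=\frac{v_i-\alpha}2(a_{i+1}-a_i)$.
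\begin{enumerate}
\item For $i<n$ we have $a_{i+1}\leq\frac{1+a_i}2$, and the minimum of $h(a)-v_ia$ on $[a_i,a_{i+1}]$ is attained at $a_{i+1}$.
\item On $[a_n,a_{n+1}]$ we have $h(a)-ua\geq h(a_n)-ua_n-O(\e)$.
\item $\displaystyle\sum_{i<n}\kappa_i+\frac2{d+1}\Big(\alpha-h(a_n)-\frac w2(1-a_n)\Big)\leq A\alpha+O(\e^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J=\lceil\e^{-1/2}\rceil$ and $u_j=\alpha+\frac jJ(u-\alpha)$. We proceed in rounds, starting from $b_0=0$. If $1-b_0\leq4\e$, stop. Otherwise, for $1\leq j\leq J$, let $b_j$ be the largest minimizer of $h(a)-u_ja$ on $[b_0,\frac{1+b_0}2]$. Then $b_0\leq b_1\leq\dots\leq b_J$. If $b_J=b_0$, stop. Otherwise record each nondegenerate interval $[b_{j-1},b_j]$ with the slope $u_j$, and begin a new round from $b_J$.

Suppose two consecutive rounds move $b$ to $b'$ and $b'$ to $b''$. Then $b''>b'$ and $h(b'')-ub''\leq h(b')-ub'$. As $b'$ was the largest minimizer, $b''>\frac{1+b}2$. So there are $O(\log\frac1\e)$ rounds. The recorded intervals and slopes are the $[a_i,a_{i+1}]$ and $v_i$, and they satisfy (1). A round at most halves the distance to $1$, so $a_n<1-2\e$. Either stopping rule gives (2).

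For $j\geq2$, the choice of $b_{j-1}$ gives $h(b_j)-h(b_{j-1})\geq u_{j-1}(b_j-b_{j-1})$. So by \eqref{balance},
$$\frac{u_{j-1}-\alpha}2(b_j-b_{j-1})\leq A\big(h(b_j)-h(b_{j-1})\big).$$
This also holds for $j=1$, where the left side vanishes. Summing, we get $\sum\kappa_i\leq Ah(a_n)+O(1/J)$. Finally $1-a_n\geq(\alpha-h(a_n))/\alpha$, so the second term in (3) is at most $A(\alpha-h(a_n))$.
\end{proof}

\section{An estimate at one scale}
For $x\in X$ and a bounded Borel function $f$ on $X\times Y$, let $\nu_x[f]$ be the image of $f(x,y)|x-y|^{-\frac{d-1}2}d\mu(y)$ under $y\mapsto|x-y|$. It is supported in the interior of $I=[0,1]$. Fix an even function $\chi\in C_0^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Let $S_N$ be the Fourier multiplier on $\R$ with symbol $\chi(r/N)$. Let $P_N=S_N-S_{N/2}$, with symbol $\chi_N$.

\begin{proposition}\label{key}
If $1/\e$ is a sufficiently large integer, there is $\eta>0$ with the following property. For all large $R$ there is a Borel function $m:X\times Y\to[0,1]$, which is $R$-Lipschitz in $y$, such that
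\begin{equation}\label{key1}
\iint_G(1-m)\,d\lambda\,d\mu\lesssim R^{-\eta},
\end{equation}
and, uniformly over $R^{1-\e}\leq N\leq R$ and Borel sets $Y'\subset Y$,
\begin{equation}\label{key2}
\int\|P_N\nu_x[m1_{Y'}]\|_{L^1(I)}\,d\lambda(x)\lesssim R^{-\e}.
\end{equation}
\end{proposition}

Set $m=0$ for the pins discarded in Lemma \ref{profiles}. It suffices to treat one class $X_h$. Take $a_i,v_i,\kappa_i$ from Lemma \ref{scales} and put $v_n=u$. For $0\leq i\leq n+1$ let $\cD_i=\{Q_{a_i}(x):x\in X_h\}$, and let $\ell_i\approx R^{-a_i}$ be the side of these cubes. For $i\leq n$ put $\rho_i=R^{-a_{i+1}+4\e}$.

\subsection{The cutoff}
For $i\leq n$ and $Q\in\cD_i$, let $\sigma_Q$ be the restriction of $\lambda$ to the union of the cubes of $\cD_{i+1}$ inside $Q$. Let $g_i$ be the minimum of $h(a)-v_ia$ on $[a_i,a_{i+1}]$. By Lemma \ref{profiles},
$$\sigma_Q(B(z,r))\lessapprox R^{-g_i}r^{v_i}\qquad(r\geq\ell_{i+1}).$$
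So Lemma \ref{tubes} applies to $\sigma_Q$ with $v=v_i$, $\rho=\rho_i$ and $M=R^{-g_i+O(\e)}\ell_i^{v_i}$. By parts (1) and (2) of Lemma \ref{scales}, the thresholds for heavy lines are
\begin{equation}\label{Lambda}
\Lambda_i=R^{-h(a_{i+1})+\kappa_i+O(\e)}\quad(i<n),\qquad\Lambda_n=R^{-h(a_n)-\frac w2(1-a_n)+O(\e)}.
\end{equation}
For lines $L,L'$ put $d_Q(L,L')=\sup_{z\in Q}|\operatorname{dist}(z,L)-\operatorname{dist}(z,L')|$, and define
$$m_Q(L)=\max\Big\{0,\ 1-\rho_i^{-1}\inf_{L'\text{ not heavy}}d_Q(L,L')\Big\}.$$
Then $m_Q=1$ on the lines that are not heavy, and
\begin{equation}\label{light}
m_Q(L)>0\quad\Longrightarrow\quad\sigma_Q(L(\rho_i))\leq\Lambda_i.
\end{equation}
Moreover, for $x\in Q$, $x'\in\R^d$ and unit vectors $\omega,\omega'$,
\begin{equation}\label{Lip}
|m_Q(x+\R\omega)-m_Q(x'+\R\omega')|\lesssim\rho_i^{-1}\big(|x-x'|+\ell_i|\omega-\omega'|\big).
\end{equation}
For $x\in X_h$ define
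$$m(x,y)=\prod_{i=0}^nm_{Q_{a_i}(x)}\big(x+\R\,\omega(x,y)\big).$$
Its Lipschitz constant in $y$ is $\lesssim\max_i\ell_i/\rho_i\leq R^{1/2}$. Summing the conclusion of Lemma \ref{tubes} over $Q$ and $i$ gives \eqref{key1}.

\subsection{Reduction to the extension operator}
Fix $N$ and $Y'$, and let $\mu'=\mu|_{Y'}$. Choose dyadic numbers $\gamma_0\leq\dots\leq\gamma_n$ with $\gamma_i\approx(N\ell_i)^{-1/2}$. Since $a_{i+1}\leq\frac{1+a_i}2$ and $a_n<1-2\e$,
\begin{equation}\label{sizes}
\ell_{i+1}+\ell_i\gamma_i\lesssim R^{-3\e}\rho_i,\qquad\ell_{i+1}^{-1}\lesssim R^\e N\gamma_i,\qquad N\ell_i\gtrsim R^\e\qquad(i\leq n).
\end{equation}
Let $\psi\in C^\infty(S^{d-1})$ equal $1$ within $\frac1{20}$ of $e_d$ and vanish at distance more than $\frac1{10}$. Use the first $d-1$ coordinates as a chart. Decompose $\psi=\sum_\theta\psi_\theta$ by a smooth partition of unity indexed by the dyadic cubes $\theta$ of side $\gamma_0$, and fix $\omega_\theta\in\operatorname{supp}\psi_\theta$. Let $\cC_i$ be the set of dyadic cubes $\tau$ of side $\gamma_i$ that contain some $\theta$. For each $\tau$ let $\omega_\tau$ be one of the $\omega_\theta$ with $\theta\subset\tau$. Put
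$$\Phi_\theta(z,t)=\int_0^\infty\int_{S^{d-1}}e^{2\pi ir(z\cdot\omega-t)}\psi_\theta(\omega)\,d\omega\,\chi_N(r)\,r^{\frac{d-1}2}dr.$$
For $z\in X-Y$, stationary phase gives, with a constant $c_d\neq0$,
$$|z|^{-\frac{d-1}2}e^{2\pi ir|z|}=c_d\,r^{\frac{d-1}2}\int e^{2\pi irz\cdot\omega}\psi(\omega)\,d\omega+O(r^{-1}).$$
So, by Plancherel, up to an error $O(N^{-1/2})$ in $L^2(dt)$,
\begin{equation}\label{rep}
P_N\nu_x[m1_{Y'}](t)=2\operatorname{Re}\Big(c_d\sum_\theta\int m(x,y)\,\Phi_\theta(x-y,t)\,d\mu'(y)\Big).
\end{equation}

We need the usual kernel bound (cf. \cite{SSS}). In the variable $\xi=r\omega$, the amplitude of $\Phi_\theta$ is $N^{-\frac{d-1}2}$ times a bump function adapted to a box of size $N\times N^{1/2}\times\dots\times N^{1/2}$. For $t\in I$ this stays true after multiplication by $e^{-2\pi it(|\xi|-\xi\cdot\omega_\theta)}$. Hence
$$|\Phi_\theta(z,t)|\lesssim N\big(1+N|z\cdot\omega_\theta-t|+N^{1/2}\operatorname{dist}(z,\R\omega_\theta)\big)^{-10d},$$
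and so, for $x\in X$ and $y\in Y$,
\begin{equation}\label{kernel}
\sum_\theta\big(1+N^{1/2}|\omega(x,y)-\omega_\theta|\big)\|\Phi_\theta(x-y,\cdot)\|_{L^1(I)}\lesssim1.
\end{equation}

We now replace $m(x,y)$ by a function of $x$ and $\theta$. Let $x\in X_h$, $Q=Q_{a_i}(x)$ and $\theta\subset\tau\in\cC_i$. For $i<n$ put
$$\widetilde m_i(x,\theta)=m_Q(z_P+\R\omega_\tau),\qquad P=Q_{a_{i+1}}(x).$$
For $i=n$ we use wave packets. Fix a Schwartz function $\zeta\geq0$ on $\R^{d-1}$, with compact Fourier support, whose integer translates sum to $1$. Rescaling it to a lattice of spacing $\ell_n\gamma_n$ in $\omega_\tau^\perp$ gives a partition of unity $\{\zeta_T\}$ on $\R^d$. Each $\zeta_T$ is constant in the direction $\omega_\tau$ and is concentrated around a line $L_T$. Let $\mathbb T_{Q,\tau}$ consist of the $T$ with $\operatorname{dist}(L_T,Q)\leq\ell_n$, and put
$$\widetilde m_n(x,\theta)=\sum_{T\in\mathbb T_{Q,\tau}}m_Q(L_T)\,\zeta_T(x).$$
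The omitted $\zeta_T$ sum to $\lesssim R^{-1}$ on $Q$, as $\gamma_n\lesssim R^{-\e/2}$. Also $\sum_T\zeta_T(x)\operatorname{dist}(x,L_T)\lesssim\ell_n\gamma_n$. Let $\widetilde m=\prod_{i\leq n}\widetilde m_i$. All factors lie in $[0,1]$, so \eqref{Lip} and \eqref{sizes} give
$$|m(x,y)-\widetilde m(x,\theta)|\lesssim R^{-3\e}\big(1+N^{1/2}|\omega(x,y)-\omega_\theta|\big).$$
By \eqref{kernel}, replacing $m$ by $\widetilde m$ in \eqref{rep} costs $\lesssim R^{-3\e}$ in $L^1(I)$. The sum over $\theta$ in \eqref{rep} then becomes $\int_0^\infty e^{-2\pi irt}\chi_N(r)U_r(x)\,dr$, where
$$U_r(x)=\sum_\theta\widetilde m(x,\theta)F_\theta(x),\qquad F_\theta(x)=r^{\frac{d-1}2}\int e^{2\pi irx\cdot\omega}\widehat{\mu'}(r\omega)\psi_\theta(\omega)\,d\omega.$$
By Cauchy--Schwarz and Plancherel in $t$, \eqref{key2} will follow from
\begin{equation}\label{goal}
\int_{N/4}^N\int_{X_h}|U_r|^2\,d\lambda\,dr\lesssim R^{-2\e}.
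\end{equation}

\subsection{Ball inflation}
Fix $r\in[N/4,N]$. For $Q\in\cD_i$ and $\tau\in\cC_i$, $i\leq n$, define
$$F_{Q,\tau}=\sum_{\theta\subset\tau}\Big(\prod_{j<i}\widetilde m_j(x,\theta)\Big)F_\theta,$$
where $x$ is any point of $Q\cap X_h$; the coefficients do not depend on this choice. Fix a weight $W\approx(1+|z|)^{-10d}$ such that $W^{1/2}$ has Fourier support in the unit ball. (Convolve $(1+|z|)^{-5d}$ with a nonnegative band-limited Schwartz function, and square.) Put $W_Q(z)=W((z-z_Q)/\ell_i)$ and
$$\mathcal M_i=\sum_{Q\in\cD_i}\sum_{\tau\in\cC_i}\frac1{\ell_i}\int|F_{Q,\tau}|^2W_Q.$$
Plancherel on the hyperplanes $z_d=\text{const}$ gives
\begin{equation}\label{M0}
\mathcal M_0\lesssim\int_{S^{d-1}}|\widehat{\mu'}(r\omega)|^2d\omega.
\end{equation}

\begin{lemma}\label{inflation}
For $i<n$ we have $\mathcal M_{i+1}\lessapprox R^{\kappa_i}\mathcal M_i$.
\end{lemma}

\begin{proof}
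Let $P\in\cD_{i+1}$ lie in $Q\in\cD_i$, and let $\tau'\in\cC_{i+1}$. Then
$$F_{P,\tau'}=\sum_{\tau\in\cC_i,\ \tau\subset\tau'}m_Q(z_P+\R\omega_\tau)F_{Q,\tau}.$$
By \eqref{sizes}, the Fourier supports of the functions $F_{Q,\tau}W_P^{1/2}$ overlap $\lessapprox1$ times. Say that $P$ is active for $\tau$ if $m_Q(z_P+\R\omega_\tau)>0$. Let $V_{Q,\tau}$ be the sum of $W_P$ over the active $P\subset Q$. By Plancherel,
\begin{equation}\label{orth}
\mathcal M_{i+1}\lessapprox\sum_{Q\in\cD_i}\sum_{\tau\in\cC_i}\frac1{\ell_{i+1}}\int|F_{Q,\tau}|^2V_{Q,\tau}.
\end{equation}

Suppose a tube of radius $\ell_{i+1}$ parallel to $\omega_\tau$ contains the center of an active cube $P$. Every cube of $\cD_{i+1}$ centered in this tube lies within $\rho_i$ of $z_P+\R\omega_\tau$, and has mass $R^{-h(a_{i+1})+O(\e)}$. By \eqref{light} and \eqref{Lambda}, the tube contains $\lessapprox R^{\kappa_i}$ centers of active cubes in $Q$. Hence the integral of $V_{Q,\tau}$ over any line parallel to $\omega_\tau$ is $\lessapprox R^{\kappa_i}\ell_{i+1}$. Outside $3Q$ we have the pointwise bound $V_{Q,\tau}\lesssim(\ell_{i+1}/\ell_i)^{9d}W_Q$. Let $\varphi(t)=\ell_i^{-1}(1+|t|/\ell_i)^{-20d}$. Using the first bound for $V_{Q,\tau}1_{3Q}$ and the second for the rest, we get
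$$\int V_{Q,\tau}(z-t\omega_\tau)\varphi(t)\,dt\lessapprox R^{\kappa_i}\frac{\ell_{i+1}}{\ell_i}W_Q(z).$$
On the Fourier support of $F_{Q,\tau}$ we have $|\xi\cdot\omega_\tau-r|\lesssim N\gamma_i^2\approx\ell_i^{-1}$. Therefore
$$|F_{Q,\tau}(z)|^2\lesssim\int|F_{Q,\tau}(z+t\omega_\tau)|^2\varphi(t)\,dt.$$
Inserting the last two estimates in \eqref{orth} proves the lemma.
\end{proof}

\subsection{Decoupling}
\begin{lemma}\label{last}
We have $\displaystyle\int_{X_h}|U_r|^2d\lambda\lessapprox R^{d-1-\frac{d-1}{d+1}\alpha}\Lambda_n^{\frac2{d+1}}\mathcal M_n$.
\end{lemma}

\begin{proof}
Fix $Q\in\cD_n$. Let $\phi_Q$ be a Schwartz function adapted to $Q$, with $|\phi_Q|\geq1$ on $Q$ and Fourier support in $B(0,\ell_n^{-1})$. For $\tau\in\cC_n$ and $T\in\mathbb T_{Q,\tau}$ with $m_Q(L_T)>0$, put
$$f_T=m_Q(L_T)\,\zeta_T\,\phi_Q\,F_{Q,\tau}.$$
Then $|U_r|\leq|\sum_Tf_T|$ on $X_h\cap Q$. Identify $T$ with the tube of length $\ell_n$ and width $\ell_n\gamma_n$ around $L_T$, centered at the point of $L_T$ nearest to $z_Q$. Let $|z|_T$ be the distance from $z$ to that center after $T$ is rescaled to unit size.

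The functions $F_{Q,\tau}$ and $f_T$ have Fourier support in a bounded dilate of the box dual to $T$ centered at $r\omega_\tau$. Set
$$H_T^2=\frac1{|T|}\int|F_{Q,\tau}(z)|^2(1+|z|_T)^{-20d}dz.$$
The reproducing formula gives $|F_{Q,\tau}(z)|\lesssim H_T(1+|z|_T)^{10d}$. Thus $|f_T(z)|\lesssim_jH_T(1+|z|_T)^{-j}$ for every $j$. Also $\sum_{T\in\mathbb T_{Q,\tau}}H_T^2|T|\lesssim\int|F_{Q,\tau}|^2W_Q$.

Let $\sigma=\lambda|_{X_h\cap Q}\leq\sigma_Q$ and $D=N\ell_n$, so that $R^\e\lesssim D\leq R$. Balls of radius $1/r$ have $\sigma$-mass $\lessapprox R^{-\alpha}$. By \eqref{sizes} and \eqref{light}, $\sigma(D^{2\e}T)\leq\Lambda_n$. Translate $z_Q$ to the origin, dilate by $r$, and apply Lemma \ref{weighted} of the Appendix. Its error term is negligible, because $\Lambda_n\geq R^{-O(1)}$. We obtain
$$\int_{X_h\cap Q}|U_r|^2d\lambda\lessapprox R^{-\frac{d-1}{d+1}\alpha}\Lambda_n^{\frac2{d+1}}\frac{r^d}{N\ell_n}\sum_{\tau\in\cC_n}\int|F_{Q,\tau}|^2W_Q.$$
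Now sum over $Q$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{key}]
Since $\mu'\leq\mu$, the Frostman condition gives $\int_{|\xi|\leq N}|\widehat{\mu'}|^2\lesssim N^{d-s}$ uniformly in $Y'$ (see \cite[Lemma 3.1]{Liu19}). So the integral of \eqref{M0} over $r\in[N/4,N]$ is $\lessapprox R^{1-s}$. By Lemmas \ref{inflation} and \ref{last} and by \eqref{Lambda}, the left side of \eqref{goal} is $\lesssim R^{\,\Xi+O((n+1)\e)}$, where
$$\Xi=d-s-\alpha+\sum_{i<n}\kappa_i+\frac2{d+1}\Big(\alpha-h(a_n)-\frac w2(1-a_n)\Big).$$
By Lemma \ref{scales}, the whole exponent is at most
$$d-s-\beta_d(\alpha)+O\big(\e^{1/2}\log\tfrac1\e\big).$$
This is less than $-2\e$ when $\e$ is small, which proves \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{ac}}
Proposition \ref{key} says nothing about the mass removed outside $G$, and that mass need not be summable over scales. We therefore accumulate the cutoffs, so that each pair is paid for a bounded number of times.

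Fix $\e$ as in Proposition \ref{key}. For $j\geq j_0$, with $j_0$ large, let $R_j=2^{\lfloor(1+\e)^j\rfloor}$, so that $R_j^{1-\e}\leq R_{j-1}<R_j$. Let $m^{(j)}$ be the function given by the proposition at scale $R_j$. Fix an integer $J$ with $(1+\e)^{-J}<\frac\e{8d}$, and put
$$b_j=\prod_{j_0\leq i\leq j-J}m^{(i)},\qquad b_\infty=\prod_{i\geq j_0}m^{(i)}.$$
Write $\|\cdot\|_*$ for the norm of $L^1(X\times I,\,d\lambda\,dt)$, and $\Pi_j=S_{R_j}-S_{R_{j-1}}$. The kernels of $S_N$ and $\Pi_j$ are bounded in $L^1$ uniformly.

The Lipschitz constant of $b_j$ in $y$ is at most $\sum_{j_0\leq i\leq j-J}R_i\lesssim R_j^{\e/(4d)}$. Split $Y$ into $O(R_j^{\e/2})$ Borel sets of diameter at most $R_j^{-\e/(2d)}$. On each of them, $b_j$ is within $O(R_j^{-\e/(4d)})$ of a $[0,1]$-valued function of $x$ alone. Also, $\Pi_j$ is a sum of $O(\log R_j)$ operators $P_N$ with $R_j^{1-\e}\leq N\leq R_j$. So \eqref{key2} gives
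$$\|\Pi_j\nu_x[b_jm^{(j)}]\|_*\lesssim R_j^{-\e/2}\log R_j+R_j^{-\e/(4d)},$$
which is summable in $j$.

Next, $b_j$ is at most the product of those $m^{(i)}$ with $j_0\leq i<j$ and $i\equiv j\pmod J$. Telescoping in each residue class gives
$$\sum_{j\geq j_0}b_j(1-m^{(j)})\leq J$$
pointwise. Hence $\sum_j\|\Pi_j\nu_x[b_j]\|_*<\infty$. Since $b_j$ decreases, we also have $\sum_j|b_j-b_{j-1}|\leq1$. The identity
$$S_{R_j}\nu_x[b_j]-S_{R_{j-1}}\nu_x[b_{j-1}]=\Pi_j\nu_x[b_j]+S_{R_{j-1}}\nu_x[b_j-b_{j-1}]$$
now shows that $S_{R_j}\nu_x[b_j]$ converges in $L^1(I)$ for $\lambda$-a.e. $x$. It also converges to $\nu_x[b_\infty]$ as a distribution. So $\nu_x[b_\infty]$ is absolutely continuous for $\lambda$-a.e. $x$.

For such $x$, the singular part of $\nu_x[1]$ has mass at most $C_d\int(1-b_\infty(x,y))\,d\mu(y)$. By \eqref{key1},
$$\iint(1-b_\infty)\,d\lambda\,d\mu\leq1-\lambda\times\mu(G)+C\sum_{j\geq j_0}R_j^{-\eta}.$$
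We can make this arbitrarily small by choosing first $G$ and then $j_0$. Thus $\nu_x[1]$ is absolutely continuous for $\lambda$-a.e. $x$. Since $|x-y|\approx1$ on $X\times Y$, so is the image of $\mu$ under $y\mapsto|x-y|$.\qed

\appendix
\section{A weighted form of refined decoupling}
Let $D\geq2$ and $p=\frac{2(d+1)}{d-1}$. Consider a boundedly overlapping family of caps $\tau\subset S^{d-1}$ of radius $\approx D^{-1/2}$, with centers $\omega_\tau$. For each $\tau$ consider a boundedly overlapping family of tubes $T\subset B(0,CD)$ parallel to $\omega_\tau$, of length $\approx D$ and width $\approx D^{1/2}$. Suppose that $\widehat{f_T}$ is supported in a box centered at $\omega_\tau$, of size $O(D^{-1})$ along $\omega_\tau$ and $O(D^{-1/2})$ in the other directions. Suppose also that $|f_T(z)|\lesssim_jH_T(1+|z|_T)^{-j}$ for all $j$. Put $f=\sum_Tf_T$.

The following is \cite[Theorem 4.2]{GIOW}, in its usual formulation with rapidly decaying tails, summed over the dyadic sizes of the wave packets.

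\begin{theorem}[Refined decoupling]\label{refined}
If $\Omega$ is a union of $D^{1/2}$-cubes, each meeting at most $M\geq1$ of the dilates $D^\e T$, then
$$\int_\Omega|f|^p\lesssim_\e D^{O(\e)}M^{\frac p2-1}\sum_TH_T^p|T|.$$
\end{theorem}

Its weighted consequence is known (see \cite{GIOW}, \cite{CIW}). We derive the version used above.

\begin{lemma}\label{weighted}
Let $\sigma$ be a measure on $B(0,CD)$ with $\sigma(B(z,1))\leq\sigma_0$ for all $z$, and $\sigma(D^{2\e}T)\leq\sigma_1$ for all $T$. Then for every $j$,
$$\int|f|^2d\sigma\lesssim_{\e,j}\Big(D^{O(\e)}\sigma_0^{\frac{d-1}{d+1}}\sigma_1^{\frac2{d+1}}+D^{-j}\sigma_0\Big)\frac1D\sum_TH_T^2|T|.$$
\end{lemma}

\begin{proof}
Since $\widehat f$ has bounded support, $\int|f|^2d\sigma\lesssim\int|f|^2g$, where $g=\sigma*|\phi|$ for a fixed Schwartz function $\phi$. We have $g\lesssim\sigma_0$. The integral of $g$ over $CD^\e T$ is $\lesssim\sigma_1$, up to $\sigma_0$ times an arbitrarily large negative power of $D$. That error goes into the second term of the lemma. So do the packets with $H_T\leq D^{-C_j}\max_{T'}H_{T'}$, and the cubes that meet no $D^\e T$.

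Split the remaining packets into $O(\log D)$ classes in which $H_T\approx H$, and consider one class, with $n$ members and sum $f'$. For dyadic $M$ let $\Omega_M$ be the union of the lattice $D^{1/2}$-cubes that meet $\approx M$ of the dilates $D^\e T$ from this class. Double counting gives $\int_{\Omega_M}g\lesssim n\sigma_1/M$, up to the same error. By H\"older's inequality and Theorem \ref{refined},
\begin{align*}
\int_{\Omega_M}|f'|^2g&\lesssim D^{O(\e)}\Big(\frac{n\sigma_1}M\Big)^{1-\frac2p}\Big(\sigma_0M^{\frac p2-1}nH^p|T|\Big)^{\frac2p}\\
&=D^{O(\e)}\sigma_0^{\frac2p}\sigma_1^{1-\frac2p}\,nH^2|T|^{\frac2p}.
\end{align*}
Here $1-\frac2p=\frac2{d+1}$ and $|T|^{2/p}\approx|T|/D$. Summing over $M$ and over the classes completes the proof.
\end{proof}

\end{document}
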